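\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\oCH}{\overline{\rm CH}}
\newcommand{\Coker}{{\rm Coker}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\simto}{\buildrel\sim\over\longrightarrow}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\nopagebreak\medskip}
\newcommand{\subs}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title[Chow groups of generic hypersurfaces]
{Chow groups of generic hypersurfaces\\ containing a subvariety}
\author{Claude}
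\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the generic hypersurface section of large degree containing
a closed subscheme $Z$ of a projective variety. We prove that, modulo
the hyperplane class and the cycles coming from the ambient variety,
$X$ has the same Chow groups as $Z$. This holds for cycles of every
dimension, with integral coefficients and in any characteristic.
The same method shows that the Chow groups of an arbitrary projective
scheme are those of a smooth cubic hypersurface over a rational
function field, modulo the hyperplane class. It also proves, for large
degree, the nonvanishing of the higher infinitesimal invariants
expected by M.~Saito. The main tool is a residue with values in Chow
groups, taken at the boundary of a two-parameter family of curves.
\end{abstract}
\maketitle

\centerline{Introduction}

\bigskip\noindent
Let $Y\subset\bP^N$ be a projective variety of dimension $n\ge1$ over
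an algebraically closed field $k$, and $Z\subsetneq Y$ a closed
subscheme. Both may be singular. Fix $\delta\ge1$ such that
$\cI_Z(\delta)$ is generated by global sections. For $d\ge\delta$,
view $B=\Gamma(Y,\cI_Z(d))$ as an affine space, and put $K=k(B)$.
The zero scheme $X\subset Y_K$ of the tautological section is the
{\it generic} hypersurface section of degree $d$ containing $Z$.
Intersection with $X$ defines a map $\CH_{m+1}(Y)\to\CH_m(X)$.
For a subscheme $T$ of a projective space with hyperplane class $H$,
we set
$$
\oCH_m(T)=\CH_m(T)/H\cdot\CH_{m+1}(T).
$$

\subs{Theorem 1.} {\it Assume $d\ge(2n+4)\delta$. Then for every $m$
the direct image by $i:Z_K\to X$ induces an isomorphism}
$$
\oCH_m(Z)\simto\Coker\bigl(\CH_{m+1}(Y)\to\oCH_m(X)\bigr).
$$

\medskip
The surjectivity is elementary, and the content of the theorem is the
injectivity. One has to divide by $H$, because $i_*(dH\cdot z)$ is the
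restriction of a cycle on $Y$. For $Y=\bP^n$ and $0\le m<n$ we get
$\CH_m(X)_\bQ\simeq\bQ\oplus\oCH_m(Z)_\bQ$. In this case no bound
smaller than $n+1$ is possible in general, see (2.5).

For divisors, Theorem~1 is a form of the Noether--Lefschetz theorem
with base locus of Lopez [10] and Brevik and Nollet [4]. For cohomology
classes of middle dimension, see Otwinowska and Saito [12] and
Di~Gennaro and Franco [6]. Below the middle dimension, cycles on a
smooth hypersurface are homologically trivial modulo the ambient
variety, and they have been studied by means of higher infinitesimal
invariants [15], [17]. That method applies to cycles with a nonzero
Hodge-theoretic invariant, and it is only conjectured that every non
torsion cycle has one. Theorem~1 needs no hypothesis of this kind.
Over $\bC$ it gives

\subs{Corollary 1.} {\it Assume that $k$ is a countable subfield of
$\bC$ and $d\ge(2n+4)\delta$. If $X'\subset Y_\bC$ is a very general
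hypersurface section of degree $d$ containing $Z_\bC$, then
$$
\oCH_m(Z)_\bQ\to\Coker\bigl(\CH_{m+1}(Y_\bC)_\bQ\to\CH_m(X')_\bQ\bigr)
$$
is injective.}

\medskip
Every cycle on a complex variety is defined over such a field $k$.
When $Z$ is empty, $Y$ is smooth and $d$ is large, Nori [11] conjectures
that the cokernel in Corollary~1 vanishes for $m\ge1$. Corollary~1 is
the lower bound in the analogue of this conjecture with base locus.
We do not prove the upper bound: Theorem~1 describes only the cycles
which are defined over $K$.

If the dimension is allowed to grow, the degree can be fixed in advance.

\subs{Theorem 2.} {\it Let $Z$ be a non empty projective scheme over
$k$, and $d\ge3$. There are a finitely generated purely transcendental
extension $K$ of $k$, a smooth hypersurface $X$ of degree $d$ in a
projective space over $K$, and an integer $c<\dim X-\dim Z$, such that
$$
\CH_m(Z)\simto\oCH_{m+c}(X)\quad\text{whenever}\,\,\,m+c<\dim X.
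$$
If $Z$ is smooth, this is induced by a correspondence.}

\medskip
So the Chow groups of smooth cubic hypersurfaces are as general as
those of arbitrary projective schemes, although a hypersurface has only
one nontrivial cohomology group.

\subs{Corollary 2.} {\it Assume given, for each smooth complex
projective variety $X$, a subspace $N(X)\subset\CH_*(X)_\bQ$, and assume
that these subspaces are preserved by correspondences. If $N(X)=0$ for
all smooth cubic hypersurfaces, then $N(X)=0$ for all $X$.}

\medskip
This applies to the kernel of the arithmetic cycle map of [2], [14],
and to the intersection of the terms of Shuji Saito's filtration [16].
The conjectured vanishing of these groups is thus reduced to cubics.
A reduction to hypersurfaces for a different problem, the Schur
finiteness of motives, is due to Ayoub [3].

Our last result concerns the infinitesimal invariants themselves.
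Let $k=\bC$, let $Y$ be smooth, and let $Z$ be reduced with irreducible
components $E_1,\dots,E_r$ of dimension $m$. Write $n=2m+s+1$ and
$p=m+s$, and assume $s\ge1$. Let $U\subset\bP(B)$ be a non empty affine
Zariski open set parametrizing smooth hypersurfaces, with universal
family $\cX_U\to U$. We use the invariants $\delta_U^j$ of
[15, Corollary~1].

\subs{Theorem 3.} {\it Assume $d\ge\max(2p,p+2)\,\delta$. Then the
classes of the $E_j\times U$ in $H^{2p}(\cX_U,\bQ)$ are linearly
independent modulo the image of $H^{2p}(Y,\bQ)$.

Assume moreover that $H^q(\bP^N,\bQ)\to H^q(Y,\bQ)$ is surjective for
$q\ne n$. Choose $c_j\in\bQ$ so that $\xi_j=[E_j\times U]-c_jH^p$ has
degree zero on the fibers. Then
$\delta_U^s(\xi_1),\dots,\delta_U^s(\xi_r)$ are linearly independent.}

\medskip
For two disjoint components of the same degree, M.~Saito [15, 3.3]
expected that one of the $\delta^s_U(\xi_j)$ is nonzero, possibly under
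further conditions on $d$. He proved this for $s=1$, with a better
bound on $d$, see [15, 3.4].

For the proof of Theorem~1 we let $X$ degenerate so that, in a small
neighborhood of $Z$, it approaches a subscheme of a product $Z\times V$.
Here $V$ is an affine hypersurface which is covered by a product of
curves. We then have to recover a cycle $z$ from its exterior product
with points on these curves. Statements of this type are known modulo
a prime, by one-parameter degenerations (Schoen [18], Gabber [5],
Schreieder [19], and [1]), and for cycles with a nonzero
Hodge-theoretic invariant (Rosenschon and Saito [13]). We use two
parameters, and this gives a left inverse on integral Chow groups.
It is a version with coefficients in Chow groups of the singularity of
a normal function in the sense of Green and Griffiths [9].

Section~1 constructs this left inverse. Theorem~1 is proved in
Section~2, and Theorem~2 in Section~3. Section~4 contains the
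topological form of the construction, which yields Theorem~3.

\sect{1. Residues of cycles on degenerating curves}

\subs{1.1.~Chow groups.}
Schemes are separated and of finite type over a field, and dimensions
are taken over that field. We use the following facts from
[8, Chapters 1--3 and 20.3].

(a) If $\cT\to S$ is a morphism to a variety, the restriction to the
generic fiber is surjective on Chow groups. Its kernel is generated by
the {\it vertical} subvarieties, i.e.\ those which do not dominate $S$.
The pull-back to a vector bundle is bijective. The Chow group of the
complement of the zero section in a line bundle $L$ on $T$ is
$\CH_*(T)/c_1(L)\CH_*(T)$.

(b) Let $D$ be a Cartier divisor, or the zero scheme of any section of
a line bundle. For a cycle $z$ supported on $W$, there is a class
$D\cdot z$ on $W\cap|D|$. It is $c_1(\cO(D))\cap z$ if $W\subset|D|$.
These operations are additive in $D$, commute with one another, and
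satisfy the projection formula.

(c) Let $\cT\to\bA^1_F$ be any morphism, and $\tau$ the coordinate.
The specialization $\CH_m(\cT_{F(\tau)})\to\CH_m(\cT_0)$ is defined by
lifting a class to $\cT$ and intersecting with $\{\tau=0\}$. It commutes
with proper direct images and with the operations in (b), and it is the
identity on the constant cycles of a constant family.

By (a) and (c), Chow groups do not change under a purely transcendental
extension of the ground field. We make this identification throughout.

\subs{1.2.~A family of curves.}
Let $\ell$ be a prime, and $F$ a field in which the group $\mu$ of
$\ell$-th roots of unity has order $\ell$. Let $C$ be the affine curve
over the rational function field $F(a,b)$ defined by
$$
(1-a)(1-b)\,y^\ell=(1-a/x)(1-bx),\qquad xy\ne0.
\leqno(1.2.1)
$$
For $\zeta\in\mu$ it has the rational point $P_\zeta=(1,\zeta)$.

We construct a model of $C$ over the open set
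$S=\{(1-a)(1-b)(1-ab)\ne0\}$ of $\bA^2_F$. Let $\cP$ be the blow-up of
$S\times\bP^1$ along the disjoint curves $\{a=0,\,x=0\}$ and
$\{b=0,\,x=\infty\}$, with exceptional divisors $D'_1$ and $D'_2$. Write
$$
\dv(a)=D_1+D'_1,\qquad\dv(b)=D_2+D'_2.
$$
The functions $u=a/x$ and $v=bx$ are morphisms $\cP\to\bP^1$. If
$(f)_0$ denotes the divisor of zeros of $f$, then
$$
D'_1=(x)_0-(x/a)_0,\qquad D_2=(bx)_0-(x)_0.
\leqno(1.2.2)
$$
The fiber of $\cP$ over the origin is the chain of three lines
$D'_1\cap D_2$, $D_1\cap D_2$, $D_1\cap D'_2$, whose coordinates are
$u$, $x$, $v$. On the middle line $u=v=0$.

Let $\cC$ be the normalization of $\cP$ in the function field of $C$.
It is obtained by extracting an $\ell$-th root of
$(1-u)(1-v)/((1-a)(1-b))$. The divisor of this function consists of the
four disjoint sections $u=1$, $u=\infty$, $v=1$, $v=\infty$, with
multiplicities $\pm1$. So $\cC$ is smooth, and $C$ is the complement of
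four ramification points in the generic fiber. We keep the notation
$D_i$, $D'_i$ for the pull-backs to $\cC$.

The covering splits over the middle line. Thus on $\cC$ we have
$$
D_1\cap D_2=\coprod_{\zeta\in\mu}M_\zeta,\qquad M_\zeta\simeq\bP^1,
$$
where $y=\zeta$ on $M_\zeta$, and the $M_\zeta$ do not meet the
ramification locus. The other two components of the central fiber are
$$
\Lambda=D'_1\cap D_2=\{y^\ell=1-u\},\qquad
\Lambda'=D_1\cap D'_2=\{y^\ell=1-v\}.
$$
Each is a projective line with coordinate $y$. The curve $M_\zeta$
meets them in single points $Q_\zeta\in\Lambda$ and
$Q'_\zeta\in\Lambda'$, and
$$
D_1|_\Lambda=\sum_\zeta Q_\zeta,\quad
D_2|_{\Lambda'}=\sum_\zeta Q'_\zeta,\quad
D'_1|_{M_\zeta}=Q_\zeta,\quad D'_2|_{M_\zeta}=Q'_\zeta.
\leqno(1.2.3)
$$

Let $T$ be any scheme over $F$. For $\xi\in\CH_{m+2}(T\times\cC)$, the
class $D_1\cdot D_2\cdot\xi$ lies in
$\bigoplus_\zeta\CH_m(T\times M_\zeta)$. We define the {\it residue}
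$$
\rho_\zeta(\xi)\in\CH_m(T)
$$
to be the direct image of its $\zeta$-component by the projection $\pr$
to $T$.

\subs{1.3.~Vertical cycles.}
The essential property of the residue is the following.

\medskip\noindent
(1.3.1)\quad{\it If $W\subset T\times\cC$ is a subvariety which does
not dominate $S$, then $\rho_\zeta(W)$ is independent of $\zeta$.}

\medskip
We may assume that $W$ meets $T\times(D_1\cap D_2)$. By the symmetry
$(a,b,x)\mapsto(b,a,1/x)$, there are three cases to consider.

\medskip
{\it Case} 1: $W\subset T\times D'_1$. Then $w=D_2\cdot W$ is a class on
$T\times\Lambda$. By (1.2.3) we have
$\rho_\zeta(W)=\pr_*(Q_\zeta\cdot w)=\pr_*(c_1(\cO_\Lambda(1))\cap w)$,
which does not depend on $\zeta$.

\medskip
{\it Case} 2: $W\subset T\times D_1$. Then $D_2\cdot W=\sum w_\zeta$ with
$w_\zeta$ a class on $T\times M_\zeta$. On $M_\zeta$ we have
$\cO(D_1)\simeq\cO(-D'_1)\simeq\cO(-1)\simeq\cO(-D'_2)$. Hence
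$\rho_\zeta(W)=-\pr_*(D'_2\cdot w_\zeta)$. The class
$D'_2\cdot w_\zeta$ is the component on $T\times Q'_\zeta$ of
$$
D'_2\cdot D_2\cdot W=D_2\cdot w',\qquad w':=D'_2\cdot W,
$$
and $w'$ is a class on $T\times\Lambda'$. So
$\rho_\zeta(W)=-\pr_*(c_1(\cO_{\Lambda'}(1))\cap w')$ by (1.2.3), and
this does not depend on $\zeta$.

\medskip
{\it Case} 3: $W$ dominates an irreducible curve $\Gamma\subset S$ which
is not a coordinate axis. We show that $\rho_\zeta(W)=0$.
The function $x$ is not identically $0$ or $\infty$ on $W$, since
otherwise $W$ would lie over the ramification locus. By the projection
formula, it is enough to find a proper birational morphism $W'\to W$
such that $D_1\cdot D_2\cdot[W']$ vanishes in the Chow group of
$|D_1|\cap|D_2|\subset W'$.

Take $W'$ normal, so that it maps to the normalization of $\Gamma$.
The support $|D_1|\cap|D_2|$ splits according to the points of the
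normalization lying over the origin, and we work near one such point.
Let $\pi$ be a uniformizer there. Up to units, $a=\pi^\alpha$ and
$b=\pi^\beta$ with $\alpha,\beta\ge1$. After blowing up and normalizing
again, we may assume that $x\pi^{-i}$ is a morphism $W'\to\bP^1$ for
$-\beta\le i\le\alpha$. For $-\beta<i\le\alpha$, define Cartier divisors
on $W'$ by
$$
L'_i=(x\pi^{1-i})_0-(x\pi^{-i})_0,\qquad L_i=\dv(\pi)-L'_i.
$$
If $\pi$ and $x$ have orders $\nu$ and $\chi$ along a prime divisor,
then $L'_i$ has multiplicity
$$
\max(\chi-(i-1)\nu,0)-\max(\chi-i\nu,0).
$$
This number lies in $[0,\nu]$ and does not increase with $i$. So $L_i$
and $L'_i$ are effective, and the $L_i$ increase with $i$. Moreover
$x\pi^{1-i}=0$ on $|L'_i|$, and $x\pi^{-i}=\infty$ on $|L_i|$. It
follows that
$$
|L_i|\cap|L'_j|=\emptyset\quad\text{for}\,\,i<j.
\leqno(1.3.2)
$$
By (1.2.2), the pull-backs of $D_1$ and $D_2$ are
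$$
D_1=\sum_{0<j\le\alpha}L_j,\qquad D_2=\sum_{-\beta<i\le0}L'_i.
$$
For $i\le0<j$, consider the effective divisor $J=L_j-L_i=L'_i-L'_j$.
Its support is contained in $|L_j|\cap|L'_i|$, and
$J+L_i+L'_j=\dv(\pi)$. Using (1.3.2), we get
$$
L_j\cdot L'_i\cdot[W']=(J+L_i)\cdot(J+L'_j)\cdot[W']=\dv(\pi)\cdot[J].
$$
The last class vanishes in $\CH_*(|J|)$, because the line bundle of
$\dv(\pi)$ is trivial. Summing over $i$ and $j$, we obtain the required
vanishing. This proves (1.3.1).

\subs{1.4.~Proposition.} {\it For distinct $\zeta,\zeta'\in\mu$ and any
scheme $T$ over $F$, there is a homomorphism
$$
\rho_{\zeta,\zeta'}:\CH_m(T\times_FC)\to\CH_m(T)
$$
with the following properties. For $z\in\CH_m(T)$, it sends
$z\times P_\zeta$ to $z$, $z\times P_{\zeta'}$ to $-z$, and the other
$z\times P_\omega$ to $0$. For $w\in\CH_{m-1}(T)$, it sends $w\times C$
to $0$.}

\medskip
Here $T\times_FC$ is regarded as a scheme over $F(a,b)$. By (1.3.1), the
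difference $\rho_\zeta-\rho_{\zeta'}$ vanishes on the vertical cycles.
It also vanishes on the cycles lying over the ramification locus, which
is disjoint from $D_1\cap D_2$. By (1.1)(a) and the localization
sequence, it factors through $\CH_m(T\times_FC)$.
The closure of $P_\omega$ is a section of $\cC\to S$ which meets
$D_1\cap D_2$ transversally in one point of $M_\omega$. This gives the
values on the $z\times P_\omega$. Finally
$\rho_\zeta(w\times\cC)=\pr_*(w\times M_\zeta)=0$. The proposition
follows.

\subs{1.5.~A hypersurface.}
Let $p\ge1$ and $F_p=F(a_1,b_1,\dots,a_p,b_p)$. Let $C_i$ be the curve
(1.2.1) with parameters $a_i,b_i$, regarded over $F_p$. Define
$G\in F_p[t_0,\dots,t_p]$ by
$$
G=y^\ell\prod_{i=1}^px_i-
\prod_{i=1}^p\frac{(x_i-a_i)(1-b_ix_i)}{(1-a_i)(1-b_i)},
\leqno(1.5.1)
$$
where $y=1+t_0$ and $x_i=1+t_i$. Then $G(0)=0$ and
$\deg G=\max(2p,p+\ell)$. Let $V=\{G=0\}\subset\bA^{p+1}_{F_p}$.

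\medskip\noindent
(1.5.2)\quad{\it Let $T$ be a scheme over $F$, and
$z,w\in\CH_*(T)$. If $z\times[0]=w\times[V]$ in $\CH_*(T\times_FV)$,
then $\ell^pz=0$.}

\medskip
To prove this, use the morphism $C_1\times\dots\times C_p\to V$ defined
by $y=y_1\cdots y_p$. It is a finite \'etale covering of the open set
$\{yx_1\cdots x_p\ne0\}$. The inverse image of the origin is the sum of
the points $(P_{\zeta_1},\dots,P_{\zeta_p})$ with
$\zeta_1\cdots\zeta_p=1$. We pull back the relation, and remove the
factors $C_p,\dots,C_1$ one after another by (1.4). To remove $C_i$, we
apply (1.4) to the scheme $T\times C_1\times\dots\times C_{i-1}$ over
$F_{i-1}$.

Let $\zeta$ be a generator of $\mu$, and $\omega\in\mu$. Use
$\rho_{1,\zeta}$ for $i>1$, and $\rho_{\omega,\omega\zeta}$ for $i=1$.
The right-hand side of the relation goes to $0$. The left-hand side
goes to $e_\omega z$, where $e_\omega$ is the coefficient of $[1]$ in
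the element $[\omega](1-[\zeta])^p$ of the group ring $\bZ[\mu]$. Hence
$z$ is killed by all the coefficients of $(1-[\zeta])^p$. Their greatest
common divisor divides $(1-e^{2\pi\sqrt{-1}/\ell})^p$ in the ring of
algebraic integers, and therefore divides $\ell^p$. This proves (1.5.2).

\sect{2. Hypersurfaces containing a subvariety}

\subs{2.1.~Generic members of linear systems.}
Let $Y$ be a projective scheme over $k$, and $B$ a subspace of
$\Gamma(Y,\cO(d))$ whose base locus is $Z$ as a set. For a field
$L\supset k$ and $P\in B\otimes L$, let $X_P\subset Y_L$ be the zero
scheme of $P$. Let $X$ be the generic member.

\medskip\noindent
(2.1.1)\quad{\it The group $\CH_m(X)$ is generated by $i_*\CH_m(Z)$ and
$X\cdot\CH_{m+1}(Y)$.}

\medskip
This is the standard argument for the Franchetta property, see e.g.\ [7].
Over $Y\setminus Z$, the universal hypersurface $\cX\subset Y\times B$
is a vector bundle. The pull-back of a cycle $\eta$ to this bundle is
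$\cX\cdot(\eta\times B)$. So $\CH_m(X\setminus Z_K)$ is generated by the
classes $X\cdot\eta$ by (1.1)(a), and (2.1.1) follows from the
localization sequence.

\medskip\noindent
(2.1.2)\quad{\it Let $z\in\CH_m(Z)$ and $\eta\in\CH_{m+1}(Y)$. If
$i_*z=X\cdot\eta$ in $\oCH_m(X)$, then $i_*z=X_P\cdot\eta$ in
$\oCH_m(X_P)$ for any $L$ and any $P\in B\otimes L$.}

\medskip
To see this, extend the ground field to $L(B)$, and use (1.1)(c) to
specialize the coordinates of $B$, one at a time, to those of $P$.

Now let $h$ be the generic linear form on the ambient projective space,
defined over a purely transcendental extension $F$ of $k$. Apply (2.1.1)
to the linear forms on $Z$, which have no base point. It shows that the
image of $\CH_m(Z_F\cap\{h=0\})$ in $\CH_m(Z_F)=\CH_m(Z)$ is
$H\cdot\CH_{m+1}(Z)$. Thus
$$
\oCH_m(Z)\simto\CH_m(Z_F\setminus\{h=0\}).
\leqno(2.1.3)
$$

\subs{2.2.~Deformation to the normal cone.}
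Let $U$ be a scheme over a field $L$. Let $g=(g_1,\dots,g_R)$ be regular
functions on $U$, with common zero scheme $T$. Let
$G\in L[t_1,\dots,t_R,u_1,\dots,u_{R'}]$ be a nonzero polynomial with
$G(0,u)=0$, where $R'=0$ is allowed. Put
$$
V=\{G=0\}\subset\bA^{R+R'},\qquad
X_\tau=\{G(g/\tau,u)=0\}\subset(U\times\bA^{R'})_{L(\tau)}.
$$
Then $X_\tau$ contains $T\times\bA^{R'}$.

\medskip\noindent
(2.2.1)\quad{\it There is a homomorphism
$\sigma:\CH_*(X_\tau)\to\CH_*(T\times V)$ such that
$$
\sigma(z\times\bA^{R'})=z\times(\{0\}\times\bA^{R'})\quad
\text{for}\,\,z\in\CH_*(T).
$$
For any cycle $\eta$ on $U\times\bA^{R'}$, we have
$\sigma(X_\tau\cdot\eta)=w\times[V]$ for some $w\in\CH_*(T)$.}

\medskip
This is a variant of the specialization to the normal cone
[8, Chapter~5]. Consider
$$
\cU=\{g_j=\tau t_j\,\,(1\le j\le R)\}\subset
U\times\bA^{R+R'}\times\bA^1,\qquad\cX=\cU\cap\{G=0\}.
$$
The generic fibers of $\cU$ and $\cX$ over the $\tau$-line are
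$(U\times\bA^{R'})_{L(\tau)}$ and $X_\tau$. Their fibers over $0$ are
$T\times\bA^{R+R'}$ and $T\times V$. Let $\sigma$ be the specialization
(1.1)(c) for $\cX$. The first formula holds because $\cX$ contains the
constant family with fiber $T\times\{0\}\times\bA^{R'}$. By (1.1)(a),
the specialization of $\eta$ in $\cU$ has the form $w\times\bA^{R+R'}$.
Intersecting it with $\{G=0\}$ gives the second formula.

\subs{2.3.~Proof of Theorem~1.}
The map is surjective by (2.1.1). Let $z\in\CH_m(Z)$, and assume that
$i_*z=X\cdot\eta$ in $\oCH_m(X)$ for some $\eta\in\CH_{m+1}(Y)$.

Let $F$ and $h$ be as in (2.1.3), and put
$$
U=Y_F\setminus\{h=0\},\qquad T=Z_F\setminus\{h=0\}.
$$
Since $\cI_Z(\delta)$ is generated by global sections, $n+1$ general
sections $f_0,\dots,f_n$ of it have no common zero outside $Z$. The
functions $g_j=f_j/h^\delta$ on $U$ therefore define $T$ as a set.

Let $\ell\in\{2,3,5\}$ be different from the characteristic, and let $G$
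be the polynomial (1.5.1) with $p=n$. It has no constant term, and its
degree is at most $2n+4\le d/\delta$. Hence
$$
P=h^d\,G(g_0/\tau,\dots,g_n/\tau)
$$
belongs to $B\otimes F_n(\tau)$. We have $X_P\setminus\{h=0\}=X_\tau$ in
the notation of (2.2), with $L=F_n$ and $R'=0$. Apply (2.1.2) to $P$,
and restrict to $X_\tau$. The multiples of $H$ disappear, and we get
$z|_T=X_\tau\cdot\eta|_U$ in $\CH_m(X_\tau)$. By (2.2.1), this implies
$$
z|_T\times[0]=w\times[V]\quad\text{in}\,\,\CH_m(T\times_FV)
$$
for some $w\in\CH_*(T)$. So $\ell^nz|_T=0$ by (1.5.2). At least two
values of $\ell$ are available, and hence $z|_T=0$. By (2.1.3), the
class of $z$ in $\oCH_m(Z)$ vanishes. Theorem~1 is proved.

\subs{2.4.~Proof of Corollary~1.}
We take $X'$ whose coefficients are algebraically independent over $k$,
so that $X'=X\otimes_K\bC$ for an embedding $K\subset\bC$. The map is
well defined, since $i_*(dH\cdot z)$ is the restriction of the direct
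image of $z$ in $Y$. Assume that a nonzero multiple of $i_*z$ is the
restriction of a cycle on $Y_\bC$. The cycles and the rational
equivalences involved spread out over a finitely generated
$K$-subalgebra of $\bC$. Restrict them to a general closed point of its
spectrum, and take the norm to $K$. We find that a nonzero multiple of
$i_*z$ lies in $X\cdot\CH_{m+1}(Y)$. Now Theorem~1 shows that $z$ is
torsion in $\oCH_m(Z)$.

\subs{2.5.~Remarks.}
(i) Theorem~1 holds also for the intersection $X_1\cap\dots\cap X_e$ of
independent generic members of degrees $d_j\ge\delta$, provided that
$d_1\ge(2n+4)\delta$. Here $\CH_{m+1}(Y)$ is replaced by
$\CH_{m+e}(Y)$. The proof of (2.1.1) is unchanged, and the injectivity
follows from Theorem~1 by taking the direct image in $X_1$.

\medskip
(ii) Let $Z$ be a point of $Y=\bP^n$, so that $\delta=1$, and assume
that $n\ge2$ and $k$ has characteristic zero. If $d\le n$, then $X$ is
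rationally connected. So $\oCH_0(X)$ is torsion, while $\oCH_0(Z)=\bZ$.
The bounds in Theorems~1 and 3 thus have the correct order of growth in
$n$ in this case.

\medskip
(iii) All our statements concern rational equivalence. We do not know
whether Corollary~1 remains true modulo algebraic equivalence for
$m\ge1$.

\sect{3. Cubic hypersurfaces}

\subs{3.1.~Cones.}
Let $\widehat T$ be the affine cone over a projective scheme $T$.
By (1.1)(a) we have
$$
\CH_{m+1}(\widehat T)=\oCH_m(T)\quad\text{for}\,\,m\ge0.
\leqno(3.1.1)
$$

Let $Z$ be as in Theorem~2. After a Veronese embedding, $Z\subset\bP^N$
is a linear section of a Veronese variety, and so is defined as a set by
quadrics. Put $M=\dim Z+1$ and $\nu=(N+1)M$. Let $A\subset\bA^\nu$ be
the set of the matrices of rank at most one with $M$ columns, all of
which lie in $\widehat Z$. It is defined by quadratic forms
$g_1,\dots,g_r$. The complement of the origin in $A$ is the complement
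of the zero section in $\cO_Z(-1)^{\oplus M}$. Since $M>\dim Z$ and
$\CH_0(A)=0$, we get for every $m\in\bZ$
$$
\CH_m(Z)\simto\CH_{m+M}(A),\qquad z\mapsto\hat z.
\leqno(3.1.2)
$$

\subs{3.2.~Construction.}
Take $\ell=2$, or $\ell=3$ in characteristic $2$. The curve $C$ of (1.2)
is an open subset of a curve $C'\subset\bA^{\ell+1}$ defined by $\ell$
equations of degree two. These are
$$
xu=a,\qquad(1-a)(1-b)\,y^2=(1-u)(1-bx)
$$
for $\ell=2$, and
$$
xu=a,\qquad y'=y^2,\qquad(1-a)(1-b)\,yy'=(1-u)(1-bx)
$$
for $\ell=3$. We translate the coordinates so that $P_1$ becomes the
origin.

Choose $p>\nu+r$, and put $R=r+\ell p$. With $F=k$ in (1.5), the product
$C'_1\times\dots\times C'_p\subset\bA^{(\ell+1)p}$ is defined over $F_p$
by polynomials $g_{r+1},\dots,g_R$ of degree two without constant term.

Changing notation, let $\bP^n$ have the homogeneous coordinates
$(x,u,y_0,y)$, where
$$
x\in\bA^\nu,\quad u\in\bA^R,\quad y\in\bA^{(\ell+1)p},\qquad
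n=\nu+R+(\ell+1)p.
$$
Define
$$
Z'=\{x\in A,\,\,y=0\}\subset\bP^n.
$$
Its affine cone is $A\times\bA^{R+1}$. Put $c=M+R$. By (3.1.1) and
(3.1.2), we have an isomorphism
$$
\CH_m(Z)\simto\oCH_{m+c}(Z').
\leqno(3.2.1)
$$
It is the pull-back to the projective bundle of lines in
$\cO_Z(-1)^{\oplus M}\oplus\cO_Z^{\oplus(R+1)}$, followed by the direct
image in $Z'$. On the chart $y_0=1$, the image of $z$ is
$\hat z\times\bA^R$.

Let $B$ be the space of the forms of degree $d$ vanishing on $Z'$. Its
base locus is $Z'$. Let $X$ be its generic member, defined over
$K=k(B)$. We claim that $X$ is smooth. The linear subspace
$\Pi=\{y=0\}$ contains $Z'$, and $2\dim\Pi<n$ by the choice of $p$. For
a form of degree $d$ vanishing on $\Pi$, a singularity at a given point
imposes $n+1$ conditions if the point is not in $\Pi$, and
$n-\dim\Pi$ conditions if it is. So a general such form defines a smooth
hypersurface, and the claim follows.

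\subs{3.3.~Proof of Theorem~2.}
We have $\dim Z+c=\dim Z'<\dim X$. For $m+c<\dim X$, the cycles of
dimension $m+c$ coming from $\bP^n$ are multiples of $H$. Hence
$$
\CH_m(Z)\to\oCH_{m+c}(X)
$$
is surjective by (2.1.1) and (3.2.1). It is induced by a correspondence
if $Z$ is smooth.

Let $z$ be in the kernel. Following the Cayley trick, consider
$$
P=y_0^{d-3}\Bigl(\,\sum_{j\le r}u_jg_j(x)+
\sum_{j>r}u_j\,y_0^2\,g_j(y/y_0)\Bigr)\in B\otimes F_p.
$$
On the chart $y_0=1$, its equation is $\sum_{j=1}^Ru_jg_j=0$. We are in
the situation of (2.2), with
$$
U=\bA^\nu\times\bA^{(\ell+1)p},\quad
T=A\times C'_1\times\dots\times C'_p,\quad G=\sum_{j=1}^Rt_ju_j.
$$
As $G$ is linear in $t$, the hypersurface $X_\tau$ is independent of
$\tau$, and is this chart of $X_P$. Set
$$
z'=\hat z\times P_1\times\dots\times P_1\in\CH_*(T).
$$
By (2.1.2), the class $z'\times\bA^R$ vanishes on $X_\tau$. By (2.2.1),
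we get
$$
z'\times\{t=0\}=0\quad\text{in}\,\,\CH_*(T\times V).
$$

Here $V$ is the cone over the split quadric $Q\subset\bP^{2R-1}$, and
$\{t=0\}$ is the cone over a maximal linear subspace $L\subset Q$. By
(1.1)(a), $z'\times L$ is a multiple of the hyperplane class on
$T\times Q$. Let $L'$ be a maximal linear subspace of the other ruling.
In the Chow ring of $Q$ we have
$$
H\cdot(L-L')=0,\qquad\deg L\cdot(L-L')=\pm1.
$$
Intersecting with $L-L'$ and projecting to $T$, we obtain $z'=0$.

Now restrict $z'$ to $A\times C_1\times\dots\times C_p$, and apply
$\rho_{1,\zeta}$ of (1.4) to each of the $p$ curves. This gives
$\hat z=0$, and hence $z=0$ by (3.1.2). Theorem~2 is proved.

\subs{3.4.~Proof of Corollary~2.}
An element of $N(Z_\bC)$ comes from $z\in\CH_m(Z)_\bQ$, where $Z$ is a
model over a countable algebraically closed field $k\subset\bC$. (We may
assume that $Z$ is connected. If the element is not homogeneous, we
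argue with all $m$ at once.) Apply Theorem~2 with $d=3$, and embed $K$
in $\bC$ over $k$. The image of $z$ by the correspondence belongs to
$N(X_\bC)=0$. The map $\CH_*(X)_\bQ\to\CH_*(X_\bC)_\bQ$ is injective by
the argument in (2.4). So $z=0$.

\sect{4. Infinitesimal invariants}

\subs{4.1.~A torus.}
Let $k=\bC$ and $\ell=2$, and fix real numbers $0<\alpha,\beta<1/2$.
Let $\lambda$ be a thin ellipse with foci $\alpha$ and $1/\beta$. It does
not enclose $0$, and it crosses the unit circle transversally at two
points $\kappa_+$ and $\kappa_-$. The function
$(1-\alpha/\kappa)(1-\beta\kappa)$ has two simple zeros inside $\lambda$,
so it has a square root $\psi$ along $\lambda$. This square root changes
sign across the segment $[\alpha,1/\beta]$, whereas the product of the
principal roots $\sqrt{1-\alpha/\kappa}\,\sqrt{1-\beta\kappa}$ is
continuous near the unit circle. We may therefore assume that their
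ratio is $\pm1$ at $\kappa_\pm$.

For $(\omega,\kappa)\in S^1\times\lambda$, put
$$
a=\alpha\omega,\quad b=\beta/\omega,\quad x=\omega\kappa,\quad
y=\frac{\psi(\kappa)}{\sqrt{1-a}\,\sqrt{1-b}}.
$$
This maps the torus $S^1\times\lambda$ to the family of curves (1.2.1).
There are exactly two points with $x=1$, namely
$(\kappa_\pm^{-1},\kappa_\pm)$, and $y=\pm1$ at these points. The map
$x$ has opposite local degrees there, because $\lambda$ enters the unit
disk at one point and leaves it at the other.

Let $\Gamma$ be the product of $p$ such tori, with radii
$\alpha_i,\beta_i$. Setting $y=y_1\cdots y_p$, we get a smooth map
$\gamma\mapsto(q(\gamma),t(\gamma))$ on $\Gamma$, where $q=(a_i,b_i)_i$,
such that the polynomial $G=G_q$ of (1.5.1) satisfies
$$
G_q(t)=0,\qquad\partial G_q/\partial t_0=2yx_1\cdots x_p\ne0.
\leqno(4.1.1)
$$
There are $2^p$ points of $\Gamma$ with $t_1=\dots=t_p=0$. Half of them
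have $t_0=0$, and the others have $t_0=-2$. At all the points of the
first kind, the map $(t_1,\dots,t_p)$ has the same local degree $\pm1$,
since an even number of the $y_i$ are equal to $-1$.

\subs{4.2.~Proof of the first assertion of Theorem~3.}
It is enough to construct, for each $j$, a homology class on $\cX_U$
which pairs nontrivially with $E_j\times U$, and trivially with the
other components and with $H^{2p}(Y,\bQ)$. We take $j=1$.

Choose a smooth point $o$ of $Z$ on $E_1$, and a linear form $h$ with
$h(o)\ne0$. The codimension of $E_1$ in $Y$ is $p+1$. So there are
$f_0,\dots,f_p\in\Gamma(Y,\cI_Z(\delta))$ such that the
$g_i=f_i/h^\delta$ generate $\cI_Z$ at $o$. Let $\Delta\subset Y$ be a
small ball transversal to $Z$ at $o$, on which the $g_i$ are coordinates.
Then $\Delta\cap Z=\{o\}$.

Choose a homogeneous polynomial $\Theta$ of positive degree on $B$ which
vanishes on the complement of $U$, and $P_0\in B$ with
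$\Theta(P_0)\ne0$. By the assumption on $d$, the section
$$
P(q,\tau,\epsilon)=h^dG_q(g/\tau)+\epsilon P_0
$$
belongs to $B$. After multiplication by a power of
$\tau\prod(1-a_i)(1-b_i)$, the function $\Theta(P(q,\tau,\epsilon))$ is a
polynomial in $q,\tau,\epsilon$. It is nonzero, because its leading
coefficient in $\epsilon$ is nonzero. Let $\theta(q)$ be its coefficient
of lowest order, first in $\epsilon$ and then in $\tau$. Choose the radii
in (4.1) so that one monomial of $\theta$ dominates the sum of the
others on the torus $\{|a_i|=\alpha_i,\,|b_i|=\beta_i\}$. Then $\theta$
has no zero on this torus. Hence, for $0<|\epsilon|\ll|\tau|\ll1$, where
$\epsilon$ is chosen after $\tau$, the section
$P(q(\gamma),\tau,\epsilon)$ defines a point of $U$ for every
$\gamma\in\Gamma$.

In the coordinates $t=g/\tau$ on $\Delta$, the equation of this
hypersurface is
$$
G_q(t)+\epsilon\,(P_0/h^d)(\tau t)=0.
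$$
If $\tau$ is small, the compact set $t(\Gamma)$ lies in $\Delta$. By
(4.1.1) and the implicit function theorem, for small $\epsilon$ we can
solve this equation by a unique small change of $t_0(\gamma)$, keeping
$t_1,\dots,t_p$ fixed. We obtain a smooth map $\Gamma\to\cX_U$ whose
image in $Y$ lies in $\Delta$. It pairs trivially with $H^{2p}(Y,\bQ)$,
and it does not meet $E_j\times U$ for $j\ne1$.

The map meets $E_1\times U$ at the points where $t=0$. Since $P_0(o)=0$,
these are still the $2^{p-1}$ points of the first kind in (4.1). Near
their images, the derivative of the equation with respect to $g_0$ does
not vanish, so that $E_1\times U$ is defined in $\cX_U$ by
$g_1=\dots=g_p=0$. By (4.1), the intersection number is $\pm2^{p-1}$.
This proves the first assertion.

\subs{4.3.~Proof of the second assertion of Theorem~3.}
Let $f:\cX_U\to U$ be the projection. Since $U$ is an affine open subset
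of a projective space, $\CH^i(U)_\bQ=0$ for $i>0$. The classes $H^i$
define morphisms $\bQ_U[-2i]\to Rf_*\bQ$ for $0\le i<n$. Up to the degree
of the fibers, a left inverse of their sum is given by the maps
$\gamma\mapsto f_*(H^{n-1-i}\cdot\gamma)$. By the weak Lefschetz theorem
and the assumption on $Y$, we get
$$
Rf_*\bQ=\bigoplus_{0\le i<n}\bQ_U[-2i]\,\oplus\,R_{\rm van}[1-n],
$$
where $R_{\rm van}\subset R^{n-1}f_*\bQ$ is the local system of vanishing
cohomology.

The cycle $f_*(H^{n-1-i}\cdot\xi_j)$ has codimension $p-i$ in $U$. It
vanishes for $i\ne p$ by the above, and for $i=p$ by the choice of $c_j$.
So the invariants of $\xi_j$ of order less than $s$ vanish, and its
cohomology class lies in the summand
$$
H^{2p}(U,R_{\rm van}[1-n])=H^s(U,R_{\rm van}).
$$
This class is the image of $\delta^s_U(\xi_j)$ under the map which
forgets the Hodge filtration. By (4.2), the classes of the $\xi_j$ are
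linearly independent. The same therefore holds for the
$\delta^s_U(\xi_j)$, and Theorem~3 is proved.

\begin{thebibliography}{99}
\bibitem{1} T.~Alexandrou and S.~Schreieder, On Bloch's map for torsion
cycles over non-closed fields, arXiv:2210.03201.

\bibitem{2} M.~Asakura, Motives and algebraic de Rham cohomology, in The
arithmetic and geometry of algebraic cycles, CRM Proc. Lecture Notes 24,
Amer. Math. Soc., 2000.

\bibitem{3} J.~Ayoub, The motivic vanishing cycles and the conservation
conjecture, in Algebraic cycles and motives, Vol.~1, London Math. Soc.
Lecture Note Ser. 343, 2007.

\bibitem{4} J.~Brevik and S.~Nollet, Noether--Lefschetz theorem with base
locus, arXiv:0806.1243.

\bibitem{5} J.-L.~Colliot-Th\'el\`ene, Exposant et indice d'alg\`ebres
simples centrales non ramifi\'ees, with an appendix by O.~Gabber,
Enseign. Math. 48 (2002), 127--146.

\bibitem{6} V.~Di Gennaro and D.~Franco, Noether--Lefschetz theory with
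base locus, arXiv:1205.4528.

\bibitem{7} L.~Fu, R.~Laterveer and C.~Vial, The generalized Franchetta
conjecture for some hyper-K\"ahler varieties, J. Math. Pures Appl. 130
(2019), 1--35.

\bibitem{8} W.~Fulton, Intersection theory, 2nd ed., Springer, 1998.

\bibitem{9} M.~Green and P.~Griffiths, Algebraic cycles and singularities
of normal functions, in Algebraic cycles and motives, Vol.~1, London
Math. Soc. Lecture Note Ser. 343, 2007.

\bibitem{10} A.F.~Lopez, Noether--Lefschetz theory and the Picard group
of projective surfaces, Mem. Amer. Math. Soc. 89 (1991), no.~438.

\bibitem{11} M.V.~Nori, Algebraic cycles and Hodge theoretic
connectivity, Invent. Math. 111 (1993), 349--373.

\bibitem{12} A.~Otwinowska and M.~Saito, Monodromy of a family of
hypersurfaces containing a given subvariety, Ann. Sci. \'Ecole Norm.
Sup. 38 (2005), 365--386.

\bibitem{13} A.~Rosenschon and M.~Saito, Cycle map for strictly
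decomposable cycles, Amer. J. Math. 125 (2003), 773--790.

\bibitem{14} M.~Saito, Arithmetic mixed sheaves, Invent. Math. 144
(2001), 533--569.

\bibitem{15} M.~Saito, Direct image of logarithmic complexes and
infinitesimal invariants of cycles, in Algebraic cycles and motives,
Vol.~2, London Math. Soc. Lecture Note Ser. 344, 2007.

\bibitem{16} S.~Saito, Motives and filtrations on Chow groups, Invent.
Math. 125 (1996), 149--196.

\bibitem{17} S.~Saito, Higher normal functions and Griffiths groups,
J. Algebraic Geom. 11 (2002), 161--201.

\bibitem{18} C.~Schoen, On certain exterior product maps of Chow groups,
Math. Res. Lett. 7 (2000), 177--194.

\bibitem{19} S.~Schreieder, Infinite torsion in Griffiths groups,
arXiv:2011.15047.
\end{thebibliography}

\end{document}
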